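\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ve}{\varepsilon}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
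\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{A classification of symplectic homogenizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Viterbo's symplectic homogenization turns a function on the cotangent bundle of a torus into a function of the momenta. Monzner and Zapolsky showed that on $T^*S^1$ it is determined by five formal properties. We find all the operators which have these properties in every dimension and are compatible with stabilization and with translations and dilations of the fibers. Each Morava $K$-theory gives one, and every other one is a convex combination of these in a unique way. As an application, any stable symplectic quasi-state is described near a superheavy Lagrangian torus, on average over small scales. The proofs use generating functions and the nilpotence theorem.
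\end{abstract}

\section{Introduction and results}

Symplectic quasi-states and quasi-integrals are monotone functionals which are additive on Poisson commuting functions. The definition is elementary, but the basic non-linear examples, the Calabi quasi-state of Entov and Polterovich \cite{EP1} and Viterbo's symplectic homogenization \cite{V2}, are built from spectral invariants. This raises the question of uniqueness (see \cite[Remark 1.10]{MZ} and the survey \cite{En}): do the formal properties force such a functional to come from a spectral invariant, and if so, from which one? Monzner and Zapolsky \cite{MZ} answered it for homogenization on $T^*S^1$. We answer it for operators defined in all dimensions at once. The axioms mention no cohomology theory, yet their extreme solutions correspond exactly to the primes of stable homotopy theory.

We write $\T^n=\R^n/\Z^n$ and $T^*\T^n=\T^n(q)\times\R^n(p)$, and denote the zero section by $\zero$. Hamiltonian diffeomorphisms of $T^*\T^n$ are always generated by compactly supported Hamiltonians. For $f\in C_c(T^*\T^n)$ and $\chi\in C_c(\R^m)$, let $f\otimes\chi$ be the function $f(q,p)\chi(p')$ on $T^*\T^{n+m}$.

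\begin{defin}\label{def_hom}
A \emph{homogenization} is a sequence of operators $\cH\colon C_c(T^*\T^n)\to C_c(\R^n)$, $n\geq1$, such that:
\begin{enumerate}
\item \textbf{(Monotonicity)} $f\leq g$ implies $\cH(f)\leq\cH(g)$;
\item \textbf{(Lipschitz continuity)} $\cH$ is $1$-Lipschitz for the uniform norms;
\item \textbf{(Strong quasi-linearity)} $\cH$ is linear on Poisson commutative subspaces of $C_c^\infty(T^*\T^n)$;
\item \textbf{(Invariance)} $\cH(f\circ\phi)=\cH(f)$ for every Hamiltonian diffeomorphism $\phi$;
\item \textbf{(Lagrangian)} $\cH(f)(p)=c$ whenever $f\equiv c$ on $\T^n\times\{p\}$;
\item \textbf{(Stability)} $\cH(f\otimes\chi)=\cH(f)\otimes\chi$;
\item \textbf{(Covariance)} $\cH(f\circ(\id\times A))=\cH(f)\circ A$ for $A(p)=\lambda p+p_0$, $\lambda>0$.
\end{enumerate}
\end{defin}

Properties (i)--(v) are those of \cite[Lemma 1.3]{MZ}, which says that they determine $\cH$ for $n=1$. Viterbo's operator has all seven.

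\subsection{The classification}

Let $\cE$ be the set consisting of rational cohomology $H\Q$ and the Morava $K$-theories $K(\fp,h)$, where $\fp$ is a prime, $1\leq h\leq\infty$, and $K(\fp,\infty)=H\F_\fp$. These are multiplicative cohomology theories whose coefficients are graded fields and which satisfy the K\"unneth formula. They are the prime fields of stable homotopy theory \cite{HS}. We make $\cE$ a compact space: for each $\fp$ the set $\{1,2,\dots,\infty\}$ has its usual topology, and $H\Q$ is the point at infinity of the disjoint union of these sets.

For $f\in C_c^\infty(T^*\T^n)$ with flow $\phi_f^t$, let $S_k$ be a generating function of $\phi_f^k(\zero)$, quadratic at infinity and normalized by the action. For a ring spectrum $E$ let $\ell_E(S_k)$ be the level at which the Thom class becomes non-zero in the $E$-cohomology of the sublevel sets of $S_k$. For $E\in\cE$ put
$$\eta_E(f)=\lim_{k\to\infty}\frac{\ell_E(S_k)}{k}\,,\qquad \cH_E(f)(p_0)=\eta_E\big(f(q,p+p_0)\big)\,,$$
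and extend to continuous $f$ by continuity. Details are in subsections \ref{s_numbers} and \ref{s_operators}. For ordinary cohomology this is Viterbo's operator, by \cite{MVZ}. Our main result is:

\begin{thm}\label{thm_main}
Each $\cH_E$, $E\in\cE$, is a homogenization. Conversely, for every homogenization $\cH$ there are unique numbers $w_E\geq0$ with $\sum w_E=1$ such that
$$\cH=\sum_{E\in\cE}w_E\,\cH_E\,.$$
\end{thm}

Thus the homogenizations form the simplex of probability measures on $\cE$. The uniqueness of the weights comes from the following computation, carried out in subsection \ref{s_test}. It shows in particular that ordinary cohomology does not account for all the solutions.

\begin{prop}\label{prop_test}
Let $A$ be a non-empty finite complex and $\ve>0$. There are $n$ and $f\in C_c^\infty(T^*\T^n)$ with $0\leq f\leq1$ such that, for all $E\in\cE$,
$$\eta_E(f)=0\ \text{ if }\widetilde E^*(A)\neq0\,,\qquad \eta_E(f)\geq1-\ve\ \text{ if }\widetilde E^*(A)=0\,.$$
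\end{prop}

The axioms impose additivity only on commuting functions. Nevertheless they imply a statement about the whole group. Let $G_R$ be the group generated by the flows of time-dependent Hamiltonians supported in $\{|p|<R\}$, and put $C_n=2^{n+1}\sqrt n$.

\begin{coroll}\label{cor_qm}
For every homogenization $\cH$ there is a homogeneous quasi-morphism $\mu$ on $G_R$, of defect at most $2C_nR$, such that $\cH(f)(0)=\mu(\phi_f^1)$ for all smooth $f$ supported in $\{|p|<R\}$.
\end{coroll}

\begin{rem}
On closed manifolds several non-uniqueness results are known. Bulk deformations give a continuum of quasi-states on $S^2\times S^2$ \cite{FOOO}. For $n\geq2$ the Calabi quasi-state of $\C P^n$ depends on the characteristic of the coefficients \cite{KS}, and Sun \cite{Su} interpolated between two characteristics using $\fp$-adic valuations. These results produce examples. We know of no earlier result in dimension greater than two which lists all the solutions. For Morava $K$-theory in Floer theory see \cite{AB}, and for spectra built from generating functions see \cite{Kr}.
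\end{rem}

\begin{rem}
Both (vi) and (vii) are used in the proof. We do not classify the operators on a single $T^*\T^n$ satisfying (i)--(v). If dilations are dropped from (vii), \cite{Su} suggests that further solutions appear.
\end{rem}

\subsection{A link to Calabi quasi-states}

Polterovich asked whether the Calabi quasi-state of $\C P^n$ agrees with homogenization near the Clifford torus \cite[Question 1.7]{MZ}. Theorem \ref{thm_main} gives an asymptotic comparison which does not depend on how a quasi-state was constructed.

Let $L$ be a Lagrangian torus in a closed symplectic manifold $M^{2n}$, and fix an area form on $S^2$ and an equator $S^1\subset S^2$. Say that a quasi-state $\zeta$ on $M$ is \emph{stably supported on $L$} if there are Hamiltonian invariant symplectic quasi-states $\zeta_k$ on $M\times(S^2)^k$, $k\geq0$, such that $\zeta_0=\zeta$, $\zeta_{k+1}(F\circ\pr)=\zeta_k(F)$, and $\zeta_k(F)=0$ whenever $F$ vanishes on $L\times(S^1)^k$. Let $j$ be a Weinstein embedding of a neighborhood of $\zero$ with $j(\zero)=L$, and let $j_!$ be extension by zero. Put $f_s(q,p)=f(q,e^sp)$, so that $j_!f_s$ is defined for large $s$.

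\begin{thm}\label{thm_local}
Let $\zeta$ be stably supported on $L$. For every sequence $T\to\infty$ there are a subsequence and a probability vector $(w_E)$ such that, along the subsequence,
$$\frac1T\int_T^{2T}\zeta(j_!f_s)\,ds\longrightarrow\sum_{E\in\cE}w_E\,\eta_E(f)\qquad\text{for all }f\in C_c(T^*\T^n)\,.$$
This applies to the Calabi quasi-state of $\C P^n$ and the Clifford torus.
\end{thm}

\subsection{Stable cohomotopy}

The proof of Theorem \ref{thm_main} passes through the sphere spectrum $\bS$. A geometric construction (Proposition \ref{prop_flex}) shows that any homogenization is bounded below by $\ell_\bS$. Stability and covariance then allow us to replace a Hamiltonian by the sum of many copies of it, placed in separate variables and on very different scales. The next theorem says that only the Morava $K$-theories survive this operation. Here $\boxplus$ is the sum of functions of separate variables.

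\begin{thm}\label{thm_scales}
For every generating function $S$ quadratic at infinity over a torus,
$$\sup\ \ell_\bS(\lambda_1S\boxplus\dots\boxplus\lambda_NS)=\min_{E\in\cE}\ell_E(S)\,,$$
where the supremum is over all $N$ and all $\lambda_i>0$ with $\sum\lambda_i=1$.
\end{thm}

This is proved in section \ref{s_spectra}. The remaining proofs are in section \ref{s_proofs}.

\section{Generating functions and filtered spectra}\label{s_spectra}

We work in the $\infty$-category of spectra. A \emph{filtered spectrum} is a functor $a\mapsto Z_a$ on the ordered set $\R$. It is \emph{augmented} if compatible maps $Z_a\to\bS$ are given. Put
$$(Z\otimes Z')_c=\colim_{a+b\leq c}Z_a\wedge Z'_b\,,\qquad Z[e]_a=Z_{a+e}\,.$$
The unit $\one$ equals $\bS$ for $a\geq0$ and $0$ for $a<0$. For a ring spectrum $E$ and an augmented $Z$ let
$$\ell_E(Z)=\sup\{a\mid\text{the augmentation vanishes in }E^0(Z_a)\}\,.$$
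Then $\ell_\bS\leq\ell_E$, and an augmented map $Z\to Z'$ gives $\ell_E(Z)\geq\ell_E(Z')$.

\subsection{Spectral numbers}\label{s_numbers}

Let $\cG_n$ be the class of smooth functions $S(q,\xi)$ on $W=\T^n\times\R^k$, with $k$ arbitrary, such that $S-Q$ is $C^1$-bounded for some non-degenerate quadratic form $Q(\xi)$. In a \emph{path} $S_t$ the form $Q$ is fixed and $S_t-Q$ is $C^1$-bounded in all the variables, including $t$. Put
$$\Cr_S=\{\partial_\xi S=0\}\,,\qquad\Lambda_S=\{(q,\partial_qS(q,\xi))\mid(q,\xi)\in\Cr_S\}\subset T^*\T^n\,.$$
These sets are compact. No transversality is assumed. Multiplying $S-Q$ by a slowly varying cutoff function of $\xi$ gives it compact support, and changes neither $\Cr_S$ nor the germ of $S$ along it. We call this \emph{cutting off}. We write $S\oplus S'$ for $S(q,\xi)+S'(q,\xi')$ and $S\boxplus S'$ for $S(q,\xi)+S'(q',\xi')$.

Diagonalize $Q$ and let $\xi_-\in\R^i$ be the negative coordinates. Put $W^a=\{S<a\}$ and $\Omega=\{|\xi_-|_\infty>\rho\}$ with $\rho$ large. On $\Omega$ the flow $\xi_-\mapsto e^s\xi_-$ decreases $S$ to $-\infty$. Hence for $C\gg0$ the inclusions $W^{-C}\subset W^a\cap\Omega\subset\Omega$ are homotopy equivalences, and the same holds over any open subset of $\T^n$. Let $X(S)_a$ be the $i$-fold desuspension of the suspension spectrum of the pair $(W^a,W^a\cap\Omega)$. It is augmented by the map
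$$\xi_-\colon(W,\Omega)\to(\R^i,\R^i-0)\,,$$
whose class in $E^i(W,\Omega)=E^i(W,W^{-C})$ is the Thom class $\tau$. Define $\ell_E(S)=\ell_E(X(S))$. This is the supremum of the $a$ for which $\tau$ lifts to $E^i(W,W^a)$.

The class $\tau$ generates $E^*(W,W^{-C})$ over $E^*(\T^n)$, so $\ell_E(S)$ is invariant under fiberwise diffeomorphisms. It is also unchanged when a non-degenerate quadratic form in new variables is added. By Morse theory $\ell_E(S)$ is a critical value, $X(S)_a$ is finite for regular $a$, and $X(S)_a=0$ below all the critical values.

\begin{lemma}\label{lem_basic}
\begin{enumerate}
\item $X(S\boxplus S')\simeq X(S)\otimes X(S')$, compatibly with the augmentations.
\item $\ell_E(S\oplus S')\geq\ell_E(S\boxplus S')\geq\ell_E(S)+\ell_E(S')$. The second inequality is an equality for $E\in\cE$.
\item If $S_t$ is a path and $\partial_tS_t\geq m$ at the critical points of $S_t$, then $\ell_E(S_1)\geq\ell_E(S_0)+m$.
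\item The function $E\mapsto\ell_E(S)$ is continuous on $\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The set $\{S\boxplus S'<c\}$ is the union of the open sets $W^a\times W'^b$ with $a+b\leq c$. The pairs $(a,b)$ whose set contains a given point form a cofiltered poset. So the union is the homotopy colimit \cite[Theorem A.3.1]{Lu}. The same applies after intersecting with $\Omega\times W'\cup W\times\Omega'$.

(ii) The product of lifts of the Thom classes to $(W,W^a)$ and $(W',W'^b)$ is a class relative to $W^a\times W'\cup W\times W'^b$, and this set contains $\{S\boxplus S'<a+b\}$. This proves the second inequality. The first follows by restriction to $q=q'$. For $E\in\cE$ an exterior product of non-zero classes is non-zero, so (i) gives equality.

(iii) Fix $\ve>0$. Outside a neighborhood of the critical points on which $\partial_tS_t>m-\ve$, the gradient is bounded away from zero. So for large $N$ the total derivative of $S_t$ along the field $N\nabla S_t/(1+|\nabla S_t|^2)^{1/2}$ is at least $m-\ve$. The inverse of the time-one map sends $\{S_1<a+m-\ve\}$ into $\{S_0<a\}$. It moves points a bounded distance, so it preserves the Thom class.

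(iv) For a finite spectrum $Y$ the dimension of $E^*Y$ over $E^*$ is locally constant on $\cE$. Indeed, the Atiyah--Hirzebruch spectral sequence collapses when $\fp^h$ is large, and $H^*(Y;\Z)$ has torsion at only finitely many primes. A map $Y\to\bS$ vanishes in $E^0(Y)$ if and only if the dimension for its cofiber exceeds that for $Y$. Hence $\{E\mid\ell_E(S)>a\}$ is open and closed for every regular value $a$.
\end{proof}

\subsection{The spectral bound}

For ordinary cohomology the next lemma is Viterbo's spectral bound on tori, first proved by Shelukhin \cite{Sh}. We follow the argument of Guillermou--Vichery \cite{GV} and Viterbo \cite{V3}, which works for the sphere spectrum.

\begin{lemma}\label{lem_bound}
Let $S\in\cG_n$. If $\Cr_S\to\Lambda_S$ is injective and $\Lambda_S\subset\{|p|<R\}$, then $\ell_\bS(S\boxplus(-S))\geq-C_nR$.
\end{lemma}

\begin{proof}
Write $S\boxplus(-S)$ as the family $D_v=S(q+v,\xi)-S(q,\xi')$, $v\in\T^n$. By injectivity, the only critical value of $D_0$ is $0$. Let $\kappa\colon W\to[0,1]$ equal $1$ near $\Cr_S$ and have compact support in $\{|\partial_qS|<R\}$. For $v\in\R^n$ the bounded vector field
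$$v-(1-\kappa)\frac{\langle\partial_qS,v\rangle}{|\partial_\xi S|^2}\,\partial_\xi S$$
lifts $v$ to $W$, and the derivative of $S$ along it has absolute value at most $R|v|$.

Cover $\T^n$ by $2^n$ open sets, each of which lifts to $[-1,1]^n$. Let $U$ be an open subset of one of them. Using the time-one maps of the above fields as a change of coordinates, we have $|D_v-D_0|\leq r:=\sqrt nR$ for $v\in U$. Let $Z^U$ be defined like $X(S\boxplus(-S))$, with $v$ restricted to $U$. For $a\leq0$ the map $Z^U_{a-2r}\to Z^U_a$ factors through $U_+\wedge X(D_0)_{a-r}=0$.

Now use the cofiber sequences $Z^U\vee Z^{U'}\to Z^{U\cup U'}\to\Sigma Z^{U\cap U'}$. If the structure maps of lengths $s$ and $s'$ are null on the outer terms at levels $\leq0$, then those of length $s+s'$ are null on the middle term. Adding the sets of the cover one at a time, we find that $Z^{\T^n}_{-2^{n+1}r}\to Z^{\T^n}_0$ is null.
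\end{proof}

\subsection{Proof of Theorem \ref{thm_scales}}

The inequality $\leq$ follows from Lemma \ref{lem_basic}(ii). For the converse we fix a regular value below $\min_E\ell_E(S)$ and show that the supremum is at least this value. After an affine change of $S$, the value is $0$ and all the critical values exceed $-1$. Then $J=X(S)_0$ is a finite spectrum, and its augmentation $u\colon J\to\bS$ vanishes in $E^0(J)$ for every $E\in\cE$.

\subsubsection{Two-step filtrations}

For a map $x\colon Y\to\bS$ and $d\geq0$, let $R(x,d)$ be the augmented filtered spectrum equal to $0$ for $a<-d$, to $Y$ for $-d\leq a<0$, and to $\bS$ for $a\geq0$. Suppose that $Z$ is augmented and a null-homotopy of $Z_{-e-d}\to\bS$ is given. It defines a map $x\colon Z_{-e}/Z_{-e-d}\to\bS$ and an augmented map
\begin{equation}\label{eq_trunc}
Z\to R(x,d)[e]\,.
\end{equation}
The case $d=0$ shows that $\ell_\bS$ is superadditive under $\otimes$.

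For a finite sequence $\lambda$ of positive numbers put $|\lambda|=\sum\lambda_i$ and $R^\lambda=\bigotimes_iR(u,\lambda_i)$. By \eqref{eq_trunc} and Lemma \ref{lem_basic}(i), there is an augmented map $X(\lambda_1S\boxplus\dots\boxplus\lambda_NS)\to R^\lambda$. So it suffices to show that
$$\theta=-\sup_\lambda\frac{\ell_\bS(R^\lambda)}{|\lambda|}\in[0,1]$$
is zero.

Say that a spectrum $V$ \emph{kills} a map $x$ if $V\wedge x$ is null. When $V$ is given as a module over complex cobordism $MU$, we require $V\wedge x$ to be null as a module map. A ring spectrum or $MU$-ring spectrum $V$ kills $x\colon Y\to\bS$ if and only if $x$ vanishes in $V^0(Y)$. The next lemma holds both for spectra and for $MU$-modules.

\begin{lemma}\label{lem_short}
Let $V$ lie in the thick subcategory generated by the objects which kill $x\colon Y\to\bS$. There is an integer $s$ with the following property. If $Z=\bigotimes_iR(x,\lambda_i)$, $\ve\geq s\max\lambda_i$ and $b<a<0$, then $V$ kills
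$$Z_{a-\ve}/Z_{b-\ve}\to Z_a/Z_b\,.$$
If $V$ itself kills $x$, one can take $s=1$.
\end{lemma}

\begin{proof}
Suppose that $V$ kills $x$. Then $V\wedge R(x,d)\simeq V\wedge R(0,d)$ as filtered objects. So we may replace $x$ by $0$ in the factors of $V\wedge Z$, one at a time. Now $R(0,d)=\one\vee(Y\wedge I_d)$, where $I_d$ is the cofiber of $\one\to\one[d]$. For $\ve\geq d$ the spectrum of maps $I_d[-\ve]\to I_d$ is the fiber of $(I_d)_{\ve-d}\to(I_d)_\ve$, which is zero. Hence the structure map of length $\ve$ is null on every summand of $\bigotimes R(0,\lambda_i)$ other than $\one$, and $\one$ vanishes at negative levels.

The property passes to suspensions and retracts. If it holds for the outer terms of a cofiber sequence with constants $s'$ and $s''$, it holds for the middle term with $s'+s''$.
\end{proof}

\subsubsection{From complex cobordism to the sphere}

We use the following form of the nilpotence theorem of \cite{DHS}, due to Hopkins and Smith; see \cite{Ma} and \cite[Appendix B]{BHS}. \emph{For each prime $\fp$ there is a function $\nu(d)=o(d)$ such that, for every connective $\fp$-local spectrum, an element of $\pi_d$ of Adams--Novikov filtration at least $\nu(d)$ is zero.}

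Let $BP$ be the Brown--Peterson spectrum at $\fp$, and let $Y$ be a finite spectrum with cells of dimension at most $d$. By Spanier--Whitehead duality, a map $Y\to\bS$ is $\fp$-locally null if it factors through a composite of $\nu(d)$ maps killed by $BP$.

\begin{lemma}\label{lem_MU}
If $e>0$ and the augmentation $x$ of $R^\lambda_{-e}$ vanishes in $MU$-cohomology, then $\theta|\lambda|\leq e$.
\end{lemma}

\begin{proof}
For large $d$ we have $R^\lambda_{-e-d}=0$, so \eqref{eq_trunc} gives maps $(R^\lambda)^{\otimes k}\to R(x,d)^{\otimes k}[ke]$. Consider the augmentation of $R(x,d)^{\otimes k}$ at the level $-(s+1)d$, where $s\geq1$. Its source is finite, with cells of dimension at most a constant times $k$.

The map $x$ is rationally trivial, so it has finite order $N$. Both $\bS[1/N]$ and $BP$ kill $x$. By Lemma \ref{lem_short}, our augmentation is null after inverting $N$, and it factors through $s$ maps killed by $BP$. Apply the nilpotence theorem at the finitely many primes dividing $N$: the augmentation is null for some $s=o(k)$. Hence
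$$-\theta k|\lambda|\geq\ell_\bS\big((R^\lambda)^{\otimes k}\big)\geq-ke-o(k)\,.\qedhere$$
\end{proof}

\subsubsection{From Morava $K$-theories to complex cobordism}

Fix a prime $\fp$. Let $v_0=\fp$, let $v_1,v_2,\ldots\in MU_*$ lift the usual generators of $BP_*$, and put
$$P(j)=BP\wedge_{MU}MU/(v_0,\dots,v_{j-1})\,,\qquad B(j)=v_j^{-1}P(j)\,.$$
These are $MU$-ring spectra \cite{St}. For $j\geq1$ the map $P(j)\to H\F_\fp$ is an isomorphism on homotopy groups below degree $2\fp^j-2$. For $j\geq1$ and $Y$ finite, $B(j)_*Y$ is a free module over the domain $B(j)_*$, whose rank is the dimension of $K(\fp,j)_*Y$ \cite{JW}.

Let $\cT$ be the thick subcategory generated by the $MU$-modules which kill $u$.

\begin{lemma}\label{lem_strata}
There is an integer $m$, depending only on $u$, with the following property. Let $\cX$ be a set of maps from finite spectra to $\bS$ such that each object of $\cT$ kills some member of $\cX$. Then some smash product of $m$ members of $\cX$ vanishes in $MU$-cohomology.
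\end{lemma}

\begin{proof}
Since $u$ is rationally trivial, $Nu=0$ for some $N\geq1$. So $MU[1/N]\in\cT$. Let $\fp$ divide $N$.

We first check that each $B(j)$ kills $u$. For $j=0$ this is clear. For $j\geq1$, let $C$ be the cofiber of the dual map $\bS\to DJ$. Since $K(\fp,j)$ kills $u$, the rank of $B(j)_*C$ exceeds that of $B(j)_*DJ$ by one. So $B(j)_*\to B(j)_*DJ$ has rank zero, and it is zero because its target is free. Also $P(h)$ kills $u$ for large $h$, because $P(h)^0(J)\to H^0(J;\F_\fp)$ is then injective. Fix one such $h$ for all the primes dividing $N$.

We claim that for $0\leq j\leq h$ and $F$ in the thick subcategory generated by $MU/(v_0,\dots,v_{j-1})$, the module $V=BP\wedge_{MU}F$ kills a product of $h-j+1$ members of $\cX$. For $j=h$ this holds because $V\in\cT$. Let $j<h$ and assume the claim for $j+1$. The module $v_j^{-1}V$ lies in the thick subcategory generated by $B(j)$, so it kills some $x\colon Y\to\bS$ in $\cX$. Since $F\wedge Y$ is a compact module, the composite
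$$g\colon F\wedge Y\to F\to V$$
is annihilated by a power $v_j^s$. Thus $g$ factors through $V'=BP\wedge_{MU}F'$, where $F'$ is the fiber of $v_j^s$ on $F$. This $F'$ lies in the thick subcategory generated by $MU/(v_0,\dots,v_j)$. So $V'$ kills a product $x'$ of $h-j$ members of $\cX$, and $g\wedge x'$ is null. Since $BP$ is an $MU$-ring spectrum, it follows that $V$ kills $x\wedge x'$. The claim is proved.

Taking $j=0$ and $F=MU$, we get a product of $h+1$ members killed by $BP$. It is then killed by the spectrum $MU_{(\fp)}$, which is a wedge of suspensions of $BP$. Multiply these products over the primes dividing $N$, and add one factor killed by $MU[1/N]$. The resulting class in $MU$-cohomology vanishes at every prime, so it is zero.
\end{proof}

\subsubsection{End of the proof}

Suppose that $\theta>0$, and let $\ve>0$. Consider the sequences $\lambda$ with $|\lambda|=1$ and $\ell_\bS(R^\lambda)>-\theta-\ve$. By repeating one of them many times and rescaling, we see that $\max\lambda_i$ can be arbitrarily small. For each such $\lambda$ choose a null-homotopy of the augmentation at the level $-\theta-\ve$. It defines a map
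$$x_\lambda\colon R^\lambda_{-2\ve}/R^\lambda_{-\theta-2\ve}\to R^\lambda_{-\ve}/R^\lambda_{-\theta-\ve}\to\bS\,,$$
and \eqref{eq_trunc} gives $R^\lambda\to R(x_\lambda,\theta)[2\ve]$.

By Lemma \ref{lem_short}, each object of $\cT$ kills $x_\lambda$ when $\max\lambda_i$ is small enough. By Lemma \ref{lem_strata}, there are $\lambda^1,\dots,\lambda^m$ such that $x=x_{\lambda^1}\wedge\dots\wedge x_{\lambda^m}$ vanishes in $MU$-cohomology. Let $\lambda$ be their concatenation, so that $|\lambda|=m$. We have an augmented map
$$R^\lambda\to\big(R(x_{\lambda^1},\theta)\otimes\dots\otimes R(x_{\lambda^m},\theta)\big)[2m\ve]\,.$$
Below the level $-(m-1)\theta-2m\ve$ the augmentation of the target is either $x$ or $0$. Lemma \ref{lem_MU} therefore gives $m\theta\leq(m-1)\theta+2m\ve$, that is, $\theta\leq2m\ve$. Since $m$ does not depend on $\ve$, this is a contradiction. \qed

\section{Proofs of the main results and a computation}\label{s_proofs}

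Call a sequence of functionals $\eta\colon C_c(T^*\T^n)\to\R$, $n\geq1$, \emph{admissible} if it has the properties (i)--(iv) of Definition \ref{def_hom}, and
$$\eta(f)=c\ \text{ if }f\equiv c\text{ on }\zero\,,\qquad\eta(f\otimes\chi)=\chi(0)\eta(f)\,,\qquad\eta\big(f(q,\lambda p)\big)=\eta(f)\ \ (\lambda>0)\,.$$
The formula $\cH(f)(p_0)=\eta(f(q,p+p_0))$ is a bijection between admissible sequences and homogenizations. From now on we work with $\eta$.

\subsection{The functionals $\eta_E$}\label{s_operators}

In this subsection $E\in\cE$. The arguments are those of \cite{V1} and \cite{MVZ}. Our convention for the flow of $H$ is $\dot q=-\partial_pH$, $\dot p=\partial_qH$.

Let $\phi_t$ be the isotopy generated by $H_t$. By \cite{Si} there is a path $S_t$ of generating functions for $\phi_t(\zero)$ with
\begin{equation}\label{eq_HJ}
S_0=Q\,,\qquad\partial_tS_t=H_t(q,\partial_qS_t)\ \text{ on }\Cr_{S_t}\,.
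\end{equation}
The values of $S_1$ on $\Cr_{S_1}$ are the actions of the trajectories starting on $\zero$. They are given by the compactly supported primitive of $\phi_1^*(p\,dq)-p\,dq$, so they depend only on $\phi=\phi_1$. By the uniqueness theorem \cite{V1,Th}, a generating function $S_\phi$ of $\phi(\zero)$ with these values is unique up to stabilization and fiberwise diffeomorphism. So we may define
$$\ell(\phi)=\ell_E(S_\phi)\,,\qquad\ell(\phi,\psi)=\ell_E\big(S_\phi\oplus(-S_\psi)\big)\,.$$

If $\phi$ and $\psi$ are multiplied on the left by the same isotopy, then by \eqref{eq_HJ} the time derivative of $S_\phi\oplus(-S_\psi)$ vanishes at its critical points. By Lemma \ref{lem_basic}(iii), $\ell(\phi,\psi)$ is left invariant. In particular $\ell_E(-S_\phi)=\ell(\id,\phi)=\ell(\phi^{-1})$. Lemma \ref{lem_basic}(ii) gives
$$\ell(\phi\psi)=\ell(\psi,\phi^{-1})\geq\ell(\psi)+\ell(\phi)\,.$$
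For $\psi\in G_R$, Lemmas \ref{lem_basic}(ii) and \ref{lem_bound} give
$$\ell(\psi)+\ell(\psi^{-1})=\ell_E\big(S_\psi\boxplus(-S_\psi)\big)\geq-C_nR\,.$$
Since $\ell(\phi)\geq\ell(\phi\psi)+\ell(\psi^{-1})$, we obtain $0\leq\ell(\phi\psi)-\ell(\phi)-\ell(\psi)\leq C_nR$ on $G_R$. Hence $\mu_E(\phi)=\lim\ell(\phi^k)/k$ is a homogeneous quasi-morphism on $G_R$ of defect at most $2C_nR$, and
\begin{equation}\label{eq_close}
0\leq\mu_E(\phi)-\ell_E(S_\phi)\leq C_nR\,.
\end{equation}

We check that $\eta_E(f)=\mu_E(\phi_f^1)$ is admissible. The isotopy $\phi_f^{-t}\phi_g^t$ is generated by $(g-f)\circ\phi_f^t$. So Lemma \ref{lem_basic}(iii) and superadditivity give $\eta_E(g)-\eta_E(f)\geq\min(g-f)$. This proves (i) and (ii), and allows us to extend $\eta_E$ to continuous functions. A homogeneous quasi-morphism is conjugation invariant and additive on commuting elements. Together with continuity, this gives (iii) and (iv).

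For the remaining properties it suffices to consider smooth functions. If $f\equiv c$ on $\zero$, one can take $S_t=ct$. If $S_t$ is a path for $\chi(0)f$, then $S_t\boxplus0$ is one for $f\otimes\chi$. If $S_t$ is a path for $f$, then $\lambda S_t$ is one for $\lambda f(q,p/\lambda)$. Thus $\eta_E$ is admissible.

\subsection{From the axioms to stable cohomotopy}

In this subsection $\eta$ is any admissible sequence.

\begin{lemma}\label{lem_immersed}
For $S\in\cG_n$ and $f\in C_c^\infty(T^*\T^n)$ we have $\eta(f)\geq\min_{\Lambda_S}f$.
\end{lemma}

\begin{proof}
We may subtract from $f$ a multiple of a function $\chi(p)$ which equals $1$ on a large ball, since it commutes with $f$. So it suffices to show that $\eta(f)\geq0$ when $f>0$ on $\Lambda_S$. Cut off $S$. Then the graph of $dS$ in $T^*\T^n\times T^*\R^k$ is the image of $\zero\times\Gamma$, where $\Gamma$ is the graph of $dQ$, under a compactly supported Hamiltonian diffeomorphism $\Psi$.

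Let $h$ be a smooth function on the circle with mean zero and exactly two zeros, near which it is affine with slope $\pm1$. The torus
$$T_N=\{(\vartheta,r)\mid r_j=Nh(\vartheta_j)\text{ for all }j\}\subset T^*\T^k$$
is an exact graph. It meets $\{r=0\}$ in $2^k$ points $(\vartheta_0,0)$. Over a fixed small neighborhood of each $\vartheta_0$ use the symplectic chart $(\sqrt N(\vartheta-\vartheta_0),r/\sqrt N)$. In this chart $\{r=0\}$ and $T_N$ are transverse Lagrangian planes independent of $N$. After a linear symplectic change they become the zero section of $T^*\R^k$ and $\Gamma$. The images of these charts exhaust $T^*\R^k$ as $N\to\infty$. So for large $N$ we can implant a copy of $\Psi$ in each chart.

Let $L\subset T^*\T^{n+k}$ be the image of $\zero\times T_N$ under these $2^k$ maps. It is Hamiltonian isotopic to the zero section, and $L\cap\{r=0\}$ projects to $\Lambda_S$. By compactness, $f\otimes\chi\geq0$ on $L$ if $\chi\geq0$ is supported close to $0$. A function which is non-negative on the zero section dominates one which vanishes there. Taking $\chi(0)=1$ and using invariance, we get $\eta(f)=\eta(f\otimes\chi)\geq0$.
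\end{proof}

For $f\in C_c^\infty(T^*\T^n)$ put
$$\eta^j(f)=\eta(\chi\otimes\dots\otimes\chi\otimes f)\,,$$
with $j-1$ factors $\chi\in C_c^\infty(\R^n)$, $\chi(0)=1$. This does not depend on $\chi$, because two choices give commuting functions whose difference vanishes on the zero section.

\begin{prop}\label{prop_flex}
Let $f_1,\dots,f_N\in C_c^\infty(T^*\T^n)$, and let $S^j_t$ be paths satisfying \eqref{eq_HJ} with $H=f_j$. Then
$$\sum_j\eta^j(f_j)\geq\ell_\bS\big(S^1_1\boxplus\dots\boxplus S^N_1\big)\,.$$
\end{prop}

\begin{proof}
The path $S_t=S^1_t\boxplus\dots\boxplus S^N_t$ satisfies \eqref{eq_HJ} for the bounded function $F=f_1\boxplus\dots\boxplus f_N$. Fix $a<a'<\ell_\bS(S_1)$. We shall close up the Lagrangian suspension of the flow of $F$ by a decreasing path of generating functions, and then apply Lemma \ref{lem_immersed}.

\emph{Step 1: a map without zeros.} After adding negative squares to $S_t$, we may assume that $\dim W\leq2i-4$, where $i$ is the index of $Q$. Let $U=\{S_1<a'\}$. The Thom class in the stable cohomotopy of $(U,U\cap\Omega)$ is the coboundary of the class of $\xi_-\colon U\cap\Omega\to\R^i-0$, and it vanishes. So the latter class extends to $U$. By the Freudenthal theorem, $\xi_-|_{U\cap\Omega}$ is homotopic to the restriction of a map $U\to\R^i-0$.

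Performing this homotopy across $\rho<|\xi_-|_\infty<2\rho$, we may assume that the map equals $\xi_-$ where $|\xi_-|_\infty\geq2\rho$. Interpolate between it and $\xi_-$ across $a<S_1<a'$, and smooth the result. The set $\{S_1\leq a',\ |\xi_-|_\infty\leq2\rho\}$ is compact. So we obtain a smooth compactly supported $g\colon W\to\R^i$ such that
$$\xi_-+g\neq0\quad\text{on }\{S_1\leq a\}\,.$$

\emph{Step 2: a pointwise inequality.} Choose $\kappa\in C_c^\infty(\R^i)$ with $\kappa(0)=1$ and $\|d\kappa\|\,\|g\|<1$. With new fiber variables $z\in\R^i$, put
$$\widehat S_t=S_t(q,\xi)+C\,|z-\xi_--t\kappa(z)g(q,\xi)|^2\,.$$
The expression inside the norm has invertible derivative in $z$, so it vanishes on $\Cr_{\widehat S_t}$. Hence $\widehat S_t$ is again a path satisfying \eqref{eq_HJ} for $F$. Its quadratic form $Q_1=Q+C|z-\xi_-|^2$ has index $i$.

The function $P=|z-\xi_--\kappa g|^2+|z|^2$ vanishes only where $z=0$ and $\xi_-+g=0$, and there $S_1>a$. It grows quadratically in $(\xi_-,z)$. So for large $C$ the function $S_1+CP-a$ is everywhere positive and grows quadratically in $(\xi,z)$. For small $\delta>0$ we therefore have
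$$\widehat S_1\geq Q_0+a\,,\qquad\text{where }Q_0=\delta|\xi|^2-C|z|^2\,.$$
Since $\widehat S_1-Q_1$ is bounded, $Q_1\geq Q_0$. A form between $Q_0$ and $Q_1$ is positive definite on $\{z=0\}$, which has codimension $i$, and negative definite on a subspace of dimension $i$. So it is non-degenerate.

\emph{Step 3: closing up.} Concatenate three families: the segment from $Q_0$ to $Q_1$, the path $\widehat S_t$, and the segment from $\widehat S_1$ to $Q_0+a$. At fiberwise critical points their time derivatives are $0$, $F$, and $\leq0$, respectively. The quadratic part runs along a segment of non-degenerate forms and back, so linear changes of the fiber variables make it constant. These changes do not affect the derivatives in $q$ and $t$ at fiberwise critical points. After cutting off we have a path.

Parametrize it as $V_t$, $t\in[0,1]$, stationary near the ends and the junctions, with the middle part traversed as $\widehat S_{\beta(t)}$. We can make $\int_0^1|1-\beta'|$ arbitrarily small. So for any $\ve>0$ we can arrange that, on $\Cr_{V_t}$,
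$$\partial_tV_t\leq\beta'(t)F\leq F+m(t)\,,$$
where $m$ is smooth and periodic with $\int_0^1m=\ve$. Since $V_1=V_0+a$, the function
$$\widetilde S=V_t-at-\int_0^t(m-\ve)$$
is smooth and periodic in $t$, and belongs to $\cG_{nN+1}$. If $r$ is the momentum dual to $t$, then $F-r\geq a-\ve$ on $\Lambda_{\widetilde S}$.

Apply Lemma \ref{lem_immersed} to $(F-r)\chi(p_1)\cdots\chi(p_N)\chi'(r)$, where the cutoffs $\chi,\chi'$ equal $1$ on large balls. This is a sum of $N+1$ commuting functions. By stability, $\eta$ takes the values $\eta^j(f_j)$ on the first $N$ of them. The last one vanishes on the zero section. Hence $\sum\eta^j(f_j)\geq a-\ve$.
\end{proof}

\begin{coroll}\label{cor_bounds}
For $f\in C_c^\infty(T^*\T^n)$ we have $\eta^j(f)=\eta(f)$ for all $j$, and
$$\inf_{E\in\cE}\eta_E(f)\leq\eta(f)\leq\sup_{E\in\cE}\eta_E(f)\,.$$
\end{coroll}

\begin{proof}
Let $f$ be supported in $\{|p|<R\}$, and let $S_t$ be a path of generating functions for the flow of $kf$. Then $-S_t$ satisfies \eqref{eq_HJ} for $-k\bar f$, where $\bar f(q,p)=f(q,-p)$. Apply Proposition \ref{prop_flex} with these two functions in places $j\neq j'$ and zero elsewhere. Lemma \ref{lem_bound} gives
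$$k\eta^j(f)-k\eta^{j'}(\bar f)\geq-C_nR\,.$$
So $\eta^j(f)\geq\eta^{j'}(\bar f)$, and likewise $\eta^{j'}(\bar f)\geq\eta^{j''}(f)$ for $j''\neq j'$. Hence $\eta^j(f)$ does not depend on $j$.

Now take $f_j=\lambda_jkf(q,p/\lambda_j)$ with $\sum\lambda_j=1$, and the paths $\lambda_jS_t$. By dilation invariance,
$$k\eta(f)=\sum_j\eta^j(f_j)\geq\ell_\bS(\lambda_1S_1\boxplus\dots\boxplus\lambda_NS_1)\,.$$
Theorem \ref{thm_scales} and \eqref{eq_close} give
$$k\eta(f)\geq\min_E\ell_E(S_1)\geq k\inf_E\eta_E(f)-C_nR\,.$$
Let $k\to\infty$. The upper bound follows on replacing $f$ by $-f$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_test}}\label{s_test}

The function $f$ will vanish on a piece of a Lagrangian graph whose intersection with $\zero$ records the complex $A$. The idea of encoding a finite complex in such a Lagrangian is taken from Lazarev and Sylvan \cite{LS}.

\emph{The construction.} For large $n$ choose a smooth $g\colon S^{n-1}\to\R$ with regular value $0$ and $\{g\leq0\}\simeq A$. Let $B_\rho\subset\T^n$ be the ball of radius $\rho$ about the origin. On $B_{1/4}$ put, in polar coordinates,
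$$\sigma_0(\rho\vartheta)=\rho\,g(\vartheta)+\kappa(\rho)\,,$$
where $\kappa$ is smooth and convex, vanishes near $0$, and makes $\sigma_0$ positive on $\partial B_{1/4}$. Extend $\sigma_0$ to the rest of $\T^n$ as a positive smooth function.

Near the origin $|d\sigma_0|^2=g^2+|dg|^2$ is bounded below. At any other zero of $\sigma_0$ the differential is non-zero: either $g=0$, or the radial derivative is $\kappa'-\kappa/\rho>0$. After multiplying $\sigma_0$ by a constant, we may fix a small $c>0$ such that
$$|d\sigma_0|\geq3\quad\text{on }\{|\sigma_0|\leq2c\}-\{0\}\,.$$
Put $A_\pm=\{\sigma_0<\pm c\}$. Since $\sigma_0$ is convex along rays, $A_+$ is star-shaped. The set $A_-$ projects radially, with interval fibers, onto $\{g<-c'\}$ for some small $c'>0$. So $A_+$ is contractible and $A_-\simeq A$.

Fix a small $r$ with $|\sigma_0|<c$ on $B_{4r}$. For $\delta\ll r$ let $\sigma$ be a smooth function which equals $\sigma_0$ outside $B_\delta$ and is $O(\delta)$ on $B_\delta$. Let $h\colon\R^n\to[0,1]$ be a smooth radial function with $h(P)=|P|^2$ near $0$, with $h=1$ for $|P|\geq1$, and without critical points for $0<|P|<1$. On the open set $U=\{|p|<2\}\cup T^*B_{3r}$ define
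$$H=h\big(p+d\sigma(q)\big)\ \text{ for }q\in B_{3r}\,,\qquad H=1\ \text{ for }q\notin B_r,\ |p|<2\,.$$
The two formulas agree on the overlap. Let $f$ be the product of $H$ with a cutoff function which has compact support in $U$ and equals $1$ near $\zero\cup\{q\in\overline B_{2r},\ |p+d\sigma|\leq1\}$.

\emph{The case $\widetilde E^*(A)=0$.} Fix $t>0$ with $t\|\nabla h\|<r/2$. Up to time $t$, a point $(q_0,0)$ with $q_0\in B_\delta$ moves with constant $P=p+d\sigma(q)$ and velocity $\dot q=-\nabla h(P)$. The other points of $\zero$ are at rest. Let $\chi\colon\T^n\to[0,1]$ equal $1$ on $B_{2r}$ and have support in $B_{3r}$. Consider the function of class $\cG_n$
$$G(q;y,P)=\sigma(q+y)-\sigma(q)-\langle P,y\rangle+t-t\chi(q)\big(1-h(P)\big)\,.$$
Put $q_0=q+y$. The set $\Cr_G$ is given by $P=d\sigma(q_0)$ and $y=t\chi(q)\nabla h(P)$. For $q\in B_{3r}-B_{2r}$ these equations force $|P|\geq3$. So over the complement of $B_{2r}$ we have $y=0$, $\partial_qG=0$ and $G=t$ on $\Cr_G$. Over $B_{2r}$ we have $q=q_0-t\nabla h(P)$ and $\partial_qG=P-d\sigma(q)$. The equations are transverse, as one sees in the coordinates $(q_0,y,P)$. Thus $G$ is a normalized generating function of $\phi_f^t(\zero)$.

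A critical point of $G$ either has value $t$, or satisfies $q,q_0\in B_\delta$ and $t|\nabla h(P)|\leq2\delta$. As $\delta\to0$ the critical points therefore form two groups. The \emph{low} ones lie within $O(\delta)$ of $q=q_0=P=0$ and have values $O(\delta)$. The others have values $t-o(1)$. For $a$ between the two groups, $X(G)_a$ is a desuspension of the Conley index \cite{Co} of the set formed by the low critical points and the gradient lines between them.

On a small ball $N$ about the origin in the coordinates $(q,q_0,P)$, independent of $\delta$, the function $G$ is the member $s=1$ of the family
$$G_s=\sigma(q_0)-\sigma(q)-s\langle P,q_0-q\rangle+t|P|^2\,,\qquad0\leq s\leq1\,.$$
On $N$ we have $|\nabla G_s|\geq2$ unless $q,q_0\in B_\delta$, and in that case $|\nabla G_s|\geq2t|P|-2\delta$. So the critical values in $N$ are $O(\delta)$, while on $N-\frac12N$ the gradient has a positive lower bound independent of $s$ and of small $\delta$. A gradient line joining two of these critical points cannot cross this shell. Hence $N$ is an isolating neighborhood for all $s$, and for $s=1$ it isolates the set described above.

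By continuation, the index is that of $G_0$, which is a smash product of three indices. The factor belonging to $\sigma(q_0)$ has the homotopy type of the pair $(A_+,A_-)$, that is, of $\Sigma A$. It is $E$-acyclic, and so is $X(G)_a$. Thus $\ell_E(G)\geq t-o(1)$, with an error independent of $E$. By \eqref{eq_close}, $\eta_E(f)\geq\ell_E(G)/t\geq1-\ve$ for small $\delta$. We fix such a $\delta$.

\emph{The case $\widetilde E^*(A)\neq0$.} Let $\alpha\in E^*(\T^n,A_-)$ be the coboundary of a non-zero reduced class of $A_-$. Since $A_+$ is contractible, $\alpha$ is non-zero on $(A_+,A_-)$. So it does not lift to $E^*(\T^n,A_+)$.

Fix $k$. Let $S_s$, $0\leq s\leq k$, be a path of generating functions for $\phi_f^s(\zero)$ as in \eqref{eq_HJ}. Choose $C$ with $|S_s|<C$ on $\Cr_{S_s}$, and $M>2C+c$. Let $\sigma_M$ be the composition of $\sigma$ with a function of slope at least $1$ which is the identity on $[-c,c]$ and sends $\pm2c$ to $\pm M$. Put $V_s=S_s+\sigma_M$.

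If $|\sigma(q)|\leq2c$, then $f$ vanishes at $(q,-d\sigma_M(q))$. Indeed, for $q\in B_{3r}$ we have $H=0$ there, and otherwise the point lies outside $U$. Since $f\geq0$, such a point is at rest and has zero action. It can lie on $\phi_f^s(\zero)$ only if $d\sigma(q)=0$. So the critical points of $V_s$ over $\{|\sigma|\leq2c\}$ have $|V_s|<c$. All the others have $|V_s|>M-C>C+c$. Consequently the triples
$$\big(W,\ \{V_s<c\},\ \{V_s<-C-c\}\big)$$
form a trivial family over $[0,k]$.

The product of $\alpha$ with the Thom class in $E^*(W,\{S_s<-C\})$ gives a class in $E^*(W,\{V_s<-C-c\})$. It is defined over the whole family, so whether it lifts to $E^*(W,\{V_s<c\})$ does not depend on $s$. For $s=0$ it does not lift, by the choice of $\alpha$ and the suspension isomorphism. If $\ell_E(S_k)>2c$, it would lift for $s=k$, because
$$\{V_k<c\}\subset\{S_k<2c\}\cup\{\sigma_M<-c\}\,.$$
Hence $\ell_E(S_k)\leq2c$ for all $k$. Since $f\geq0$, we conclude that $\eta_E(f)=0$. \qed

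\subsection{Proof of Theorem \ref{thm_main} and Corollary \ref{cor_qm}}

The first assertion of the theorem was proved in subsection \ref{s_operators}. For smooth $f$ put $\widehat f(E)=\eta_E(f)$. By \eqref{eq_close} and Lemma \ref{lem_basic}(iv), $\widehat f$ is a uniform limit of continuous functions on $\cE$. Let $\cA\subset C(\cE)$ be the set of all $\widehat f$, for all $n$.

By stability, any two elements of $\cA$ come from functions $f,g$ on the same $T^*\T^n$. If $\chi=1$ on a large ball, then $f\otimes\chi$ and $\chi\otimes g$ commute. By Corollary \ref{cor_bounds}, every admissible $\eta$, and in particular every $\eta_E$, satisfies
$$\eta(a\,f\otimes\chi+b\,\chi\otimes g)=a\eta(f)+b\eta(g)\,.$$
So $\cA$ is a linear subspace, and it contains the constants. By the bounds of Corollary \ref{cor_bounds}, the rule $\widehat f\mapsto\eta(f)$ is a well-defined linear functional on $\cA$, lying between the minimum and the maximum.

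For each prime $\fp$ and $1\leq h<\infty$ there is a finite complex $A$ such that $\widetilde E^*(A)\neq0$ exactly for $E=K(\fp,j)$ with $h\leq j\leq\infty$ \cite{Mi,HS}. By Proposition \ref{prop_test}, the indicator functions of these subsets of $\cE$ lie in the closure of $\cA$. Together with the constants they span the locally constant functions. So $\cA$ is dense in $C(\cE)$.

By the Riesz theorem, our functional is integration against a unique probability measure $(w_E)$ on the countable space $\cE$. Thus $\eta=\sum w_E\eta_E$ on smooth functions, and by continuity on all functions. For Corollary \ref{cor_qm} take $\mu=\sum w_E\mu_E$. \qed

\subsection{Proof of Theorem \ref{thm_local}}

Use the products of $j$ with a fixed Weinstein embedding for the equator, and denote them again by $j$. For $f\in C_c(T^*\T^{n+k})$ and large $T$ put
$$\eta_T(f)=\frac1T\int_T^{2T}\zeta_k(j_!f_s)\,ds\,.$$
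Quasi-states are $1$-Lipschitz and the spaces $C_c$ are separable. So along a subsequence $\eta_T(f)$ converges to a limit $\eta(f)$ for all $k$ and $f$.

Dilations preserve Poisson commutativity and normalize the group of Hamiltonian diffeomorphisms. Hence $\eta$ has the properties (i)--(iv). It has the Lagrangian property by the hypothesis on $\zeta_k$, and it is dilation invariant because of the averaging. Let $F$ and $\chi$ be smooth functions on $M\times(S^2)^k$ and $(S^2)^m$, with $\chi\equiv c$ on $(S^1)^m$. Then $F\otimes\chi-c\,F\otimes1$ commutes with $F\otimes1$ and vanishes on $L\times(S^1)^{k+m}$. So $\zeta_{k+m}(F\otimes\chi)=c\,\zeta_k(F)$, which gives stability.

For tori of dimension less than $n$ define $\eta(f)=\eta(f\otimes\chi)$, where $\chi$ is smooth and $0\leq\chi\leq1=\chi(0)$. As before, this does not depend on $\chi$. All the properties are inherited; for invariance, multiply the generating Hamiltonian by a cutoff equal to $1$ near the support of $\chi$. Thus $\eta$ is admissible, and Theorem \ref{thm_main} applies.

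It remains to check the hypothesis for the Calabi quasi-state $\zeta$. Scale $S^2$ so that $\C P^n\times S^2$ is monotone. Over the algebraically closed Novikov field of \cite{EP3}, the quantum homology algebras of $\C P^n$ and $S^2$ are semisimple. Choose minimal idempotents $e$ and $e'$ in them. Then $e\otimes(e')^{\otimes k}$ is the unit of a field summand, so it defines a Hamiltonian invariant symplectic quasi-state $\zeta_k$ \cite{EP2}. The product formula for spectral invariants gives $\zeta_{k+1}(F\circ\pr)=\zeta_k(F)$, and the product of the Clifford torus with the equators is superheavy \cite{EP3}. Finally, the triangle inequality gives $\zeta_0\leq\zeta$. Both functionals are odd, so they are equal. \qed

\end{document}
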